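# Counting the solutions of random k-SAT up to condensation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma>0$ and all large $k$, we give a deterministic fully polynomial approximation scheme for the number of solutions of a random $k$-SAT formula at every density up to $2^k\ln2-\frac32\ln2-\gamma$. This matches the predicted condensation threshold and is within $0.2+\gamma$ of the satisfiability threshold. The previous bound was $2^k/\mathrm{poly}(k)$. In the same range we prove the replica symmetric formula for the number of solutions. We also give a deterministic approximation scheme for the $q$-colourings of $G(n,d/n)$, for every fixed $q$ above the chromatic number.

## 1. Introduction

Efthymiou [13] approximated the logarithm of the number of $q$-colourings of $G(n,d/n)$ for $q\ge(2+\varepsilon)d$, by inserting constraints one at a time and estimating Gibbs marginals. Montanari and Shah [22] had obtained a similar result for random $k$-SAT in the uniqueness regime. The question raised in [13] is whether deterministic counting on random instances can go beyond uniqueness, perhaps as far as the reconstruction threshold. We show that in both models it goes well beyond reconstruction.

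A *$j$-clause* is an ordered tuple of $j$ literals on distinct variables. The formula $\Phi_k(n,m)$ is a list of $m$ independent uniform $k$-clauses on $n$ variables. We write $Z$ for the number of solutions and put
$$\alpha_*=2^k\ln2-\tfrac32\ln2-\gamma .$$

**Theorem 1.** For every $\gamma\in(0,1)$ and $k\ge k_0(\gamma)$ there is a deterministic algorithm with the following property. Let $m\le\alpha_*n$. With probability $1-O(1/n)$ over $\Phi_k(n,m)$, simultaneously for all $\varepsilon\in(0,1)$, it outputs a number in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$ in time $(n/\varepsilon)^{O_k(1)}$.

For a law $\pi$ on $(0,1)$, let $\mathcal R_\alpha\pi$ be the law of $W_+/(W_++W_-)$. Here $W_\pm$ are independent copies of $\prod_{i\le d}(1-\prod_{j<k}\mu_{ij})$, with $d\sim\mathrm{Poisson}(\alpha k/2)$ and independent $\mu_{ij}\sim\pi$.

**Theorem 2.** Let $k\ge k_0(\gamma)$ and $\alpha\le\alpha_*$. The laws $\mathcal R_\alpha^h\delta_{1/2}$ converge to a law $\pi_\alpha$. For a formula with $\mathrm{Poisson}(\alpha n)$ clauses, $h$ rounds of Belief Propagation from uniform messages give the marginals with expected average error at most $2^{k-kh/5}+o(1)$. Moreover, in probability,
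$$\frac1n\ln Z\to\ln2+\int_0^\alpha \mathbb E_{\mu_1,\dots,\mu_k\sim\pi_t}\ln(1-\mu_1\cdots\mu_k)\,dt .$$

This is the replica symmetric prediction of Monasson and Zecchina [21], in integrated form.

**Theorem 3.** Let $q\ge3$, and let $0<d<2(q-1)\ln(q-1)$ be rational. There is a deterministic algorithm that, with high probability over $G(n,d/n)$ and for all $\varepsilon\in(0,1)$, approximates the number of proper $q$-colourings within a factor $1\pm\varepsilon$ in time $(n/\varepsilon)^{O_{q,d}(1)}$.

With high probability the chromatic number is at least the least integer $j$ with $d<2j\ln j$ [2]. So Theorem 3 covers every fixed $q$ above the chromatic number.

### Previous results

For random $k$-SAT, counting algorithms were known up to density about $2^{k/300}$ [15], then about $2^{k/3}$ [18], and then $2^k/\mathrm{poly}(k)$ [8]. See also [27] for fast sampling. No efficient algorithm is known even to find a solution above $(1+o_k(1))2^k\ln k/k$ [9], where the solution space shatters [1]. The satisfiability threshold is $2^k\ln2-\frac{1+\ln2}2+o_k(1)$ [11, 12]. Condensation is predicted at $2^k\ln2-\frac32\ln2+o_k(1)$ [19].

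The replica symmetric formula for $Z$ was known up to the uniqueness threshold [6]. At high density and positive temperature, Belief Propagation was known to be correct assuming replica symmetry [10]. For recent work on the general Mézard–Parisi variational formula, see [29].

Counting beyond the reach of known sampling or search algorithms was recently achieved for mean-field spin glasses in the second moment regime [5, 17]. It was also achieved for colourings and independent sets of random *regular* graphs, up to replica symmetry breaking [7]. These proofs use second moment estimates in models where $Z$ is close to its mean. In random $k$-SAT the second moment of $Z$ is exponentially too large at every positive density, and the marginals depend on the formula in a nontrivial way. Theorem 1 uses a different method.

For colourings of $G(n,d/n)$, deterministic counting by spatial mixing appears in [28], and [16] gives a sampler for $q\ge d/\ln d$ and large $d$. Theorem 3 needs asymptotically half as many colours. Its short proof is close in spirit to [5, 7, 17]. Theorem 1 is the main result.

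Our algorithms do not find solutions or certify their output. We claim no hardness above $\alpha_*$, and we do not optimise $k_0$.

### Method

We truncate an exact recursion for marginals, of the type used by Weitz [25] and Liu and Lu [20]. In the worst case this recursion amplifies errors. On a random formula the errors from successive clauses are martingale differences, and they contract in mean square. Three ingredients make this rigorous.

1. A negative moment bound shows that adding hard constraints rarely destroys most solutions (Lemma 3). Together with a first moment bound on close pairs of solutions, it lets us raise the density one clause at a time.
2. A filter on an expander keeps the estimated biases small on average, without creating a persistent error (Lemma 6). The filter is the dynamic average consensus iteration [26].
3. We measure errors in unnormalised counts, and divide by a partition function in which the branching variables take the *opposite* values. This denominator is independent of the clauses that drive the martingale (Section 5).

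The planting argument in Lemma 1 follows [1]. Combining an a priori overlap bound with a cavity contraction is an idea from Talagrand's work on the $p$-spin model [24].

## 2. Setting

Throughout, $k$ is large in terms of $\gamma$, and $n$ is large in terms of $k$. Estimates are uniform in $\alpha\in[0,\alpha_*]$. Implicit constants in functions of $n$ may depend on $k$, while those in $O(k)$ are absolute. Put
$$K=k-1,\quad r=k^{-3},\quad \eta=2^{-k}/k,\quad \delta=\eta/k,\quad J=\lfloor\delta n/16\rfloor,$$
$$D=\alpha k/2,\qquad \lambda=D2^{-K}\le k\ln2,$$
$$\bar Z=2^n(1-2^{-k})^{\alpha n},\qquad z_0=e^{-\eta n}\bar Z,\qquad z_1=e^{7\eta n}\bar Z,\qquad x^\vee=\max(x,z_0).$$
Variables lie in $V=[n]$ and take values $\pm1$. For $f\in\mathbb R^V$ let $\|f\|^2=\frac1n\sum_vf(v)^2$.

Until Section 6, $\Phi$ is a Poisson process of *timed clauses* $(t,a)$, with $t\in[0,1)$, of uniform intensity and total mass $\alpha n$. Clauses containing a given literal arrive at rate $D$. Their other literals form a uniform $K$-clause on the other variables. We use two standard facts.

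* **Mecke's formula.** We have $\mathbb E\sum_{F\subseteq\Phi,|F|=j}f(F,\Phi)=\frac{(\alpha n)^j}{j!}\mathbb Ef(F,\Phi+F)$, where on the right $F$ consists of $j$ independent uniform timed clauses.
* **Compensation.** Reveal $\Phi$ on a growing deterministic region. The derivative of the expectation of a bounded function of the revealed clauses is the expected change caused by one new clause, integrated against the arrival rate.

The *core* of $S\subseteq V$ is the formula on $V\setminus S$ consisting of the clauses that avoid $S$. Let $Z_S$ count its solutions. Let $C_S$ count its pairs of solutions with $\sum_{v\notin S}x_vy_v>rn$. For $|S|\le\delta n$, let $\mathcal G_S$ be the event that
$$Z_{S'}\le z_1\quad\text{and}\quad C_{S'}\le e^{-2\eta n}z_0^2\qquad\text{for all }S'\supseteq S\text{ with }|S'|\le\delta n .$$
It depends only on the core of $S$, and $\mathcal G_S\subseteq\mathcal G_{S'}$ when $S\subseteq S'$.

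A formula is *sparse* if choosing at most $\delta n$ of its clauses, and four literals from each, always gives a satisfiable 4-CNF formula. Sparseness survives deleting clauses, and shortening them to length at least four. Call $\Phi$ *good* if it is sparse and $\mathcal G_\emptyset$ holds.

## 3. A priori estimates

**Lemma 1.** The event $\mathcal G_\emptyset$ fails with probability $e^{-\Omega(n)}$, and $\Phi$ is good with probability $1-O(n^{-10})$.

*Proof.* If $\Phi$ is not sparse, Hall's theorem gives $5\le j\le\delta n$, a set of $j$ variables, and $j$ clauses with at least four variables each in that set. This has probability at most
$$\sum_{j=5}^{\delta n}\binom nj\frac{(\alpha nk^4(j/n)^4)^j}{j!}\le\sum_{j=5}^{\delta n}\big(e^2\alpha k^4(j/n)^2\big)^j=O(n^{-10}).$$

*A planted estimate.* Let $\Sigma(\alpha)=\ln2+\alpha\ln(1-2^{-k})$. Let $\mathbb P_x$ be the law of $\mathrm{Poisson}(\alpha n)$ independent clauses, each uniform among those satisfied by $x$. Call $x$ *crowded* if more than $\exp(n(\Sigma(\alpha)-c2^{-k}))$ solutions $y$ have $\sum x_vy_v>rn$. We claim that, for a small $c=c(\gamma)>0$,
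$$\mathbb P_x(x\text{ is crowded})\le\exp(-c2^{-k}n).\tag{1}$$

Put $\beta=\alpha/(2^k-1)\le\ln2$, so that $\Sigma(\alpha)\ge\ln2-\beta$. An assignment $y$ at distance $zn$ from $x$ is a solution with probability at most $\exp(-\beta n(1-(1-z)^k))$. The expected number of such solutions is therefore at most $e^{n(\Sigma(\alpha)+\varphi(z))}$, where
$$\varphi(z)=H(z)-(1-(1-z)^k)\ln2$$
and $H(z)\le z\ln(e/z)$ is the binary entropy. We have:

* $\varphi(z)\le z(-1.3+k^2z)$ on $[10\cdot2^{-k},k^{-3}]$;
* $\varphi(z)\le z(1+3\ln k-\sqrt k/3)$ on $[k^{-3},k^{-1/2}]$;
* $\varphi(z)\le-r^2/2+e^{-\sqrt k}$ on $[k^{-1/2},(1-r)/2]$.

Each bound is at most $-2^{-k}$, so Markov's inequality handles these distances.

Let $Y$ count the solutions within distance $10\cdot2^{-k}n$ of $x$. If $\beta\le\ln2-k^22^{-k}$, the trivial bound $Y\le e^{10k2^{-k}n}$ suffices. Otherwise $u:=e^{-k\beta}=(1+o_k(1))2^{-k}$.

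Say that $v$ *supports* a clause if it supplies the only literal true under $x$. The numbers of clauses supported by the variables are independent $\mathrm{Poisson}(k\beta)$. So the number $U$ of variables supporting none is $\mathrm{Bin}(n,u)$.

Let $y$ differ from $x$ on a set $\Delta$ with $|\Delta|\le10\cdot2^{-k}n$. It is a solution with probability at most $((1+o_k(1))u)^{|\Delta|}$. Conditioning on this event removes the clauses violated by $y$ from the intensity. Clauses supported outside $\Delta$ are unaffected. A clause supported by $v\in\Delta$ must now contain a second variable of $\Delta$, so $v$ supports none with probability $1-o_k(1)$. Hence
$$\mathbb E_x[Y2^{-U}]\le\sum_\Delta(1-u/2)^{n-|\Delta|}\big((1+o_k(1))u/2\big)^{|\Delta|}\le e^{o_k(1)2^{-k}n}.$$
Markov's inequality and a Chernoff bound for $U$ give $Y\le\exp((\ln2+\gamma/2)2^{-k}n)$, except with probability $\exp(-c'2^{-k}n)$ for some $c'(\gamma)>0$. Since $\Sigma(\alpha)\ge\Sigma(\alpha_*)=(\ln2+\gamma+o_k(1))2^{-k}$, this proves (1).

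*All cores.* There are at most $e^{\eta n}$ sets $S$ with $|S|\le\delta n$. The core of $S$ is a Poisson formula on $n'=n-|S|$ variables, of some density $\alpha'\le\alpha$. Let $m_S$ be its number of clauses, and put $\bar Z_S=2^{n'}(1-2^{-k})^{m_S}$.

The number of clauses meeting $S$ is Poisson with mean at most $n/k$, so it exceeds $3n/k$ with probability at most $e^{-n/k}$. Thus, except with probability $e^{-\Omega(n)}$, every $S$ has $m_S\ge\alpha n-4n/k$. In that case both $\bar Z_S$ and $e^{n'\Sigma(\alpha')}$ are at most $e^{5\eta n}\bar Z$.

Conditioning on $m_S$ shows that $\mathbb E[Z_S/\bar Z_S]=1$. It also shows that the number of crowded core solutions, divided by $\bar Z_S$, has expectation equal to the planted probability in (1) for $(n',\alpha')$. Apply Markov's inequality with the factor $e^{2\eta n}$, and take a union bound. We obtain, for all $S$, that $Z_S\le z_1$ and that at most $e^{-c2^{-k}n'}z_1$ core solutions are crowded. Hence $C_S\le2e^{-c2^{-k}n'}z_1^2\le e^{-2\eta n}z_0^2$. ∎

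**Lemma 2.** Suppose $\mathcal G_S$ holds. Let $\Omega\subseteq\{\pm1\}^V$ be a nonempty set of assignments satisfying the core of $S$, and put $\xi=e^{-\eta n}z_0^2/|\Omega|^2$. Let $b(v)$ be the mean of $x_v$ on $\Omega$. Let $p$ be the fraction of $\Omega$ violating a uniform $j$-clause, $j\le k$, on $V$ or on $V$ minus one variable. Then
$$\|b\|^2\le2r+\xi,\qquad \mathbb Ep=2^{-j},\qquad \operatorname{Var}p\le4kr4^{-j}+\xi .$$
Call $v$ *polarised* if $|b(v)|>1/2$. If $p>3/4$, every variable of the clause is polarised. If $|\Omega|\ge z_0$, at most $9rn$ variables are polarised.

*Proof.* At most $4^{|S|}C_S\le\xi|\Omega|^2$ pairs in $\Omega$ have $\sum_vx_vy_v>2rn$. This bounds $\|b\|^2$, which is the mean of $\frac1n\sum x_vy_v$. Any other pair violates the clause jointly with probability at most $4^{-j}(1+3r)^j$. This bounds $\mathbb Ep^2$. The remaining statements are immediate. ∎

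### Adding hard constraints

Fix $S_0$ with $|S_0|\le\delta n/2$, and an assignment $\sigma$ of $S_0$. Let $F$ be a fixed list of 4-clauses on $V\setminus S_0$, and put $S=S_0\cup\operatorname{var}(F)$. A timed clause is *admissible* if it meets $S$, has at most $k/2$ variables in $S_0$, and is not satisfied by $\sigma$.

Let $\Gamma$ be a deterministic set of admissible timed clauses. It has *size at most $T$* if there are numbers $\tau_\ell\in[0,1]$, indexed by literals, with $\sum\tau_\ell\le T$, such that every $(t,a)\in\Gamma$ contains a literal $\ell$ with $t<\tau_\ell$.

Let $\Psi(F,\Gamma)$ be the formula on $V\setminus S_0$ consisting of $F$, the core of $S$, and the clauses of $\Phi\cap\Gamma$ with their literals on $S_0$ removed.

**Lemma 3.** If $|F|\le J$ and $\Gamma$ has size at most $T$, then $\Psi=\Psi(F,\Gamma)$ satisfies
$$\mathbb E\Big[\mathbf 1\{\mathcal G_S,\ \Psi\text{ sparse}\}\big(Z_S^\vee/Z(\Psi)^\vee\big)^4\Big]\le3e^{(4\lambda+0.01)T}.$$

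*Proof.* Write $\psi(\Psi)$ for the random variable in the expectation. For $j\le2J$, let $R_j$ be the least constant such that $\mathbb E\psi\le R_je^{(4\lambda+0.01)T}$ for all $F,\Gamma,T$ with $|F|\le j$. In this range $|S|\le\delta n$, and $R_{2J}\le(z_1/z_0)^4=e^{32\eta n}$.

Let $|F|\le j<2J$. Raise the numbers $\tau_\ell$ from zero, one at a time and at unit speed. This gives sets $\Gamma_x$ of size at most $x$, increasing to $\Gamma$. Put $\Psi_x=\Psi(F,\Gamma_x)$ and $g(x)=\mathbb E\psi(\Psi_x)$. If $\Psi_0$ is sparse, then $F$ is satisfiable and $Z(\Psi_0)\ge Z_S$. So $g(0)\le1$.

A new clause can increase $\psi$ only if $\mathcal G_S$ holds and $Z(\Psi_x)>z_0$. In that case Lemma 2 applies to the solutions of $\Psi_x$, extended by $\sigma$. The arrival rate of new clauses $a$ is dominated by $D$ times the uniform law on clauses containing the current literal $\ell$. Let $p$ be the fraction of solutions violating $a\setminus\ell$.

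If $p\le3/4$, then $\psi$ is multiplied by at most $(1-p)^{-4}\le1+4p+O(p^2)$. By Lemma 2, these clauses contribute at most $(4\lambda+0.005)g(x)$ to $g'(x)$.

If $p>3/4$, choose a subclause $a'$ of $a\setminus\ell$ with four literals, all outside $S_0$. The new value of $\psi$ is at most $\psi(\Psi_x+a')$. There are at most $k^4$ choices of positions for $a'$. Given these positions, $a'$ and $\Psi_x$, the other $K-4$ variables are all polarised with probability at most $(10r)^{K-4}$. These clauses therefore contribute at most
$$Dk^4(10r)^{K-4}\max_{a'}\mathbb E\,\psi(\Psi_x+a').$$

For fixed $a'$, put $S'=S\cup\operatorname{var}(a')$. Then $\Psi_x+a'=\Psi(F+a',\Gamma')$, where $\Gamma'$ is $\Gamma_x$ together with all timed clauses that avoid $S$ and meet $S'$. This set has size at most $x+8$. Also $\mathcal G_S\subseteq\mathcal G_{S'}$ and $Z_S\le16Z_{S'}$. Therefore
$$g'(x)\le(4\lambda+0.005)g(x)+\kappa R_{j+1}e^{(4\lambda+0.01)(x+8)},$$
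where $\kappa=16^4Dk^4(10r)^{K-4}\le k^{-3k}e^{O(k)}$. Integrating gives
$$R_j\le1+200\kappa e^{32\lambda+1}R_{j+1}\le1+k^{-k}R_{j+1}.$$
Hence $R_J\le2+k^{-kJ}e^{32k\delta n}\le3$. ∎

Let $\operatorname{viol}(x)$ be the number of clauses violated by $x$. For $0<\theta<1$ define
$$Z^\theta=\sum_{x:\ \operatorname{viol}(x)\le J}\theta^{\operatorname{viol}(x)}.$$
Let $Z^\theta(\sigma)$ be the same sum restricted to extensions of a partial assignment $\sigma$.

**Corollary 4.** Let $\Phi^*$ be $\Phi$ together with $j\le J$ fixed clauses. Then
$$\mathbb E\big[\mathbf 1\{\Phi^*\text{ good}\}\,Z(\Phi)/Z(\Phi^*)^\vee\big]\le2e^{6kj},\tag{2}$$
$$\mathbb E\big[\mathbf 1\{\Phi\text{ good}\}\,Z^\theta/Z^\vee\big]\le2\exp(e^{7k}\theta n).\tag{3}$$

*Proof.* Take $S_0=\emptyset$, and let $F$ consist of the first four literals of each added clause. Let $\Gamma$ consist of all timed clauses meeting $S$. It has size at most $8j$, and $\Psi=\Phi+F$.

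If $\Phi^*$ is good, then $\Psi$ is sparse. Also $\mathcal G_S$ holds for $\Phi$, because the added clauses meet $S$. Finally, $Z(\Phi)\le16^jZ_S$ and $Z(\Phi^*)\ge Z(\Psi)$. Lemma 3 and Jensen's inequality give (2).

For (3), use $Z^\theta\le\sum_{F\subseteq\Phi,|F|\le J}\theta^{|F|}Z(\Phi-F)$, Mecke's formula and (2). ∎

Let $\mathcal A$ be the event that $\Phi$ is good and $Z\ge e^{\eta n/4}z_0$.

**Lemma 5.** $\mathbb P(\mathcal A)=1-O(n^{-10})$.

*Proof.* Regard $\Phi$ as the first $|\Phi|$ terms of an infinite sequence of independent clauses. We may assume $\big||\Phi|-\alpha n\big|\le n^{2/3}$. Apply Lemma 1 with $\gamma/2$, and condition on the number of clauses. Except with probability $e^{-\Omega(n)}$, every prefix of length $i\le\alpha n+n^{2/3}$ satisfies $\mathcal G_\emptyset$, with thresholds taken at density $i/n$.

Read the clauses in order. Skip a clause if more than $3/4$ of the current solutions violate it, and impose it otherwise. After $i$ steps, let $Z_i$ be the number of solutions and $f_i$ the number of skips. Put
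$$M_i=k^{kf_i}\,2^n(1-2^{-k})^i/Z_i .$$
Stop when $M_i>e^{\eta n/2}$ or the prefix fails $\mathcal G_\emptyset$.

Suppose the process has not stopped and $f_i\le J$. Let $S$ contain one variable from each skipped clause, so that the current solutions satisfy the core of $S$. At density $i/n$ we have $z_0\le Z_i\le2^{\delta n}z_1$. Thus $k^{kf_i}\le e^{8\eta n}$, which gives $f_i<J$. By induction, $f_i<J$ and Lemma 2 applies at every step before stopping.

With $\bar p=2^{-k}$ and $p\le3/4$,
$$\frac{1-\bar p}{1-p}\le1+\frac{p-\bar p}{1-\bar p}+5(p-\bar p)^2 .$$
The right side is nonnegative for all $p\in[0,1]$. So the conditional mean of $M_{i+1}/M_i$ is at most
$$1+5\operatorname{Var}p+k^k(10r)^k\le1+21kr4^{-k}.$$
The stopped process therefore has mean at most $e^{21\eta n/k}$. It exceeds $e^{\eta n/2}$ with probability $e^{-\Omega(n)}$.

If the process does not stop, then for $\theta=k^{-k}$ and $i=|\Phi|$ we get $Z^\theta\ge\theta^{f_i}Z_i\ge e^{-\eta n/2-o(n)}\bar Z$. Since $e^{7k}\theta\le\eta/8$, Lemma 1, (3) and Markov's inequality give $Z^\vee\ge e^{\eta n/4}z_0$ with probability $1-O(n^{-10})$. This forces $Z=Z^\vee$. ∎

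## 4. The algorithm

### An exact recursion

A *state* $\omega$ consists of a set $S\subseteq V$ and a pair $(s_v,\tau_v)\in\{\pm1\}\times[0,1]$ for each $v\in S$. In a clause of time $t$, a literal on $v\in S$ is *false in $\omega$* if $t<\tau_v$ and $s_v$ falsifies it. Otherwise it is *true in $\omega$*. Call $v$ *pinned* if $\tau_v=1$, and *cut* otherwise. Write $\omega[v,s,\tau]$ for the extension of $\omega$ to $v\notin S$.

Let $Z_\omega$ count the satisfying assignments of $V\setminus S$. Let $b_\omega(v)$ be the mean of $x_v$ over them, with $b_\omega(v)=0$ if $v\in S$ or $Z_\omega=0$.

Consider a $j$-clause $c$ of time $t$, with variables $u_1,\dots,u_j$ and falsifying values $s_1,\dots,s_j$. Starting from $\omega_0=\omega$, define the following.

* If $u_i\in S$, let $\omega_i=\omega_{i-1}$, and let $f_i$ indicate that the $i$th literal is false in $\omega$.
* Otherwise let $\omega_i=\omega_{i-1}[u_i,s_i,1]$ and $f_i=(1+s_ib_{\omega_{i-1}}(u_i))/2$.

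Put $p_\omega(t,c)=f_1\cdots f_j$. Exactly $Z_\omega p_\omega(t,c)$ solutions violate $c$.

Let $v\notin S$, and let $\ell$ be the literal on $v$ falsified by $s$. Raising $\tau_v$ from $0$ to $1$ imposes the clauses containing $\ell$ one at a time. Hence
$$Z_{\omega[v,s,1]}=Z_{\omega[v,s,0]}\prod_{(t,a)\in\Phi:\ \ell\in a}\big(1-p_{\omega[v,s,t]}(t,a\setminus\ell)\big).\tag{4}$$
The factor $Z_{\omega[v,s,0]}$ does not depend on $s$.

### The estimates

Fix a symmetric stochastic rational $n\times n$ matrix $A$, with $2^{O(k)}$ nonzero entries per row and with norm at most $\chi=2^{-k}$ on $\mathbf 1^\perp$. An $O(k)$th power of the walk on an explicit constant-degree expander will do. Such expanders exist for every large $n$ [3].

For each state define vectors $\tilde b^h_\omega,y^h_\omega,\hat b^h_\omega\in\mathbb R^V$, all zero for $h=0$. Let $\hat p^h$ be defined like $p$, with $\hat b^h$ in place of $b$. For $h\ge1$, let $\hat W_s$ be the product in (4) with $\hat p^{h-1}$ in place of $p$. Set
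$$\tilde b^h_\omega(v)=\frac{\hat W_+-\hat W_-}{\hat W_++\hat W_-},$$
$$y^h_\omega=A\big(y^{h-1}_\omega+(\tilde b^h_\omega)^2-(\tilde b^{h-1}_\omega)^2\big),$$
$$\hat b^h_\omega(v)=\tilde b^h_\omega(v)\,\mathbf 1\{y^h_\omega(v)\le4r\}.$$
Squares are coordinatewise. We take $\tilde b^h_\omega(v)=0$ if $v\in S$ or the denominator vanishes.

Coordinates are evaluated recursively, on demand. If a clause has a literal true in the current state, then $\hat p=0$ is returned without recursive calls. Only the order of the times matters. Induction on $h$ gives the following fact.

**(I)** Adding or deleting clauses that have a literal true in $\omega$ does not change $Z_\omega$, $b_\omega$, the estimates for $\omega$, or their trees of recursive calls.

**Lemma 6.** Always $\|\hat b^h_\omega\|^2\le5r$. If $\|b_\omega\|^2\le3r$, then
$$\|\hat b^h_\omega-b_\omega\|\le\frac5r\sum_{i=0}^h\chi^{h-i}\|\tilde b^i_\omega-b_\omega\|.$$

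*Proof.* Drop $\omega$ from the notation, and put $B=A-\frac1n\mathbf 1\mathbf 1^{\mathsf T}$. Unrolling the recursion gives
$$y^h=\|\tilde b^h\|^2\mathbf 1+\sum_{i=1}^hB^{h-i+1}\big((\tilde b^i)^2-(\tilde b^{i-1})^2\big).$$
The sum has norm at most $2\chi$. So if $\|\tilde b^h\|^2>5r$, at most a fraction $(2\chi/r)^2\le5r$ of the coordinates is kept. This proves the first claim.

Let $d_i=\|\tilde b^i-b\|$. Since $\|(\tilde b^i)^2-b^2\|\le2d_i$, the same identity gives
$$\big\|y^h-\|b\|^2\mathbf 1\big\|\le\Delta:=4\sum_{i=0}^h\chi^{h-i}d_i.$$
If $\|b\|^2\le3r$, at most a fraction $(\Delta/r)^2$ of the coordinates is discarded. Thus $\|\hat b^h-b\|\le d_h+\Delta/r$. ∎

## 5. Contraction

Let $\zeta=\zeta(k)>0$ be sufficiently small. Fix an integer $1\le L\le\zeta n$, and put $\theta=(L/n)^2$. All states in this section are deterministic, or independent of $\Phi$, and have $|S|\le kL$.

Let $\sigma_\omega$ assign $-s_v$ to each cut variable $v$, leaving the other variables unassigned. Let $\mathcal H_\omega$ be the event that the clauses not satisfied by $\sigma_\omega$ form a sparse formula. With $P$ the number of pinned variables, define
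$$N_\omega=2^{kL}z_0+Z^\theta(\sigma_\omega),\qquad w_\omega=\mathbf 1_{\mathcal G_S\cap\mathcal H_\omega}\frac{4^P\exp\big(-2\lambda\sum_{v\in S}(1-\tau_v)\big)}{N_\omega^2}.$$
These weights satisfy $w_\omega\le z_0^{-2}$ and have two further properties.

**(W1)** $w_{\omega[v,s,1]}\ge4w_\omega$.

**(W2)** For $t<1$ we have $w_{\omega[v,s,t]}=e^{-2\lambda(1-t)}w'$, where $w'\ge w_\omega$. The weight $w'$ depends neither on $t$ nor on the clauses containing the literal $\ell$ on $v$ that $s$ falsifies.

Indeed, extending a state enlarges the two events and cannot increase $N_\omega$. In (W2), the clauses containing $\ell$ lie outside the new core and are satisfied by the value $-s$.

**Lemma 7.** $\mathbb E[w_\omega Z_\omega^2]\le e^{kL/50}$.

*Proof.* Let $T=\sum_{v\in S}\tau_v$. We compare both $Z_\omega$ and $N_\omega$ with the core.

Raise the $\tau_v$ from zero to their final values, one at a time. Follow $G=\mathbb E[\mathbf 1_{\mathcal G_S}(Z_\omega/Z_S^\vee)^4]$, which is initially at most one. Clauses arrive at rate $D$, and each multiplies $Z_\omega^4$ by $(1-p)^4\le1-4p+6p^2$.

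The other $K$ variables avoid $S$ with probability at least $1-k\delta$. Averaging over the clause therefore gives $\mathbb Ep\ge2^{-K}(1-k\delta)$. Evaluating all literals on $S$ at the values $s_v$ can only increase $p$. So Lemma 2 gives $\mathbb Ep^2\le2\cdot4^{-K}+e^{-\eta n}z_0^2/Z_\omega^2$ when $Z_\omega>0$. It follows that
$$G'\le(-4\lambda+0.01)G+6De^{-\eta n}.$$
Since $\zeta$ is small, integration yields
$$\mathbb E\big[\mathbf 1_{\mathcal G_S}(Z_\omega/Z_S^\vee)^4\big]\le2e^{-4\lambda T+0.01|S|}.\tag{5}$$

Next let $\sigma$ be any of the $2^P$ extensions of $\sigma_\omega$ to $S$. Apply Lemma 3 with $S_0=S$, $F=\emptyset$, and $\Gamma$ the set of all admissible clauses. This set has size at most $|S|$. On $\mathcal H_\omega$ the resulting formula $\Psi$ is sparse.

Let $I$ count the clauses with more than $k/2$ variables in $S$. On $\mathcal G_S$ we have
$$Z^\theta(\sigma)^\vee\ge\theta^IZ(\Psi)^\vee .$$
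For $I\le J$ this holds because a solution of $\Psi$, extended by $\sigma$, violates at most $I$ clauses. For $I>J$ it holds because $\theta^Jz_1\le z_0$.

The Poisson variable $I$ is independent of $\Psi$ and the core, and
$$\mathbb E\theta^{-4I}\le\exp\big(\theta^{-4}\alpha n2^k(kL/n)^{k/2}\big)\le e^L.$$
Finally, $2^{-P}N_\omega$ is at least the average of $Z^\theta(\sigma)^\vee$ over $\sigma$. Convexity of $x^{-4}$ and Lemma 3 give
$$\mathbb E\big[\mathbf 1_{\mathcal G_S\cap\mathcal H_\omega}(2^PZ_S^\vee/N_\omega)^4\big]\le3e^{L+(4\lambda+0.01)|S|}.\tag{6}$$
By Cauchy–Schwarz, (5) and (6) imply $\mathbb E[w_\omega Z_\omega^2]\le\sqrt6\,e^{L/2+0.01|S|}\le e^{kL/50}$. ∎

For $0\le h\le L$ define
$$\mathcal E_h=\sup_{\omega:\ |S|\le k(L-h)}\mathbb E\big[w_\omega Z_\omega^2\|b_\omega-\hat b^h_\omega\|^2\big].$$
Define $\tilde{\mathcal E}_h$ in the same way with $\tilde b^h$.

**Lemma 8.** Let $1\le j\le k$ and $|S|+j\le k(L-h)$. Let $c$ be a uniform $j$-clause on $V$ or on $V$ minus one variable, independent of $\Phi$. Write $p=p_\omega(t,c)$ and $\hat p=\hat p^h_\omega(t,c)$. For every $\Phi$,
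$$\mathbb E_c\hat p=\mathbb E_cp\ge2^{-j}(1-k\delta),\qquad \mathbb E_c\hat p^2\le3\cdot4^{-j}.$$
Moreover, $\mathbb E[w_\omega Z_\omega^2(p-\hat p)^2]\le8k^24^{-j}\mathcal E_h$.

*Proof.* Write $\hat p=\hat f_1\cdots\hat f_j$. Fix the variables of $c$, and average over the signs from last to first. Both $f_i$ and $\hat f_i$ average to $1/2$, unless $u_i\in S$ and $t\ge\tau_{u_i}$, in which case both vanish. This proves the first statement.

By Lemma 6, the mean of $\hat f_i^2$ given the earlier literals is at most
$$\tfrac14\Big(1+\tfrac n{n-k}(5r+\delta)\Big)\le\tfrac14(1+1/k).$$
So the product of the last $l$ factors has conditional second moment at most $3\cdot4^{-l}$. Taking $l=j$ proves the second statement.

Now telescope $p-\hat p$, with true factors first and estimated factors last. Since $Z_\omega f_1\cdots f_{i-1}\le Z_{\omega_{i-1}}$,
$$Z_\omega|p-\hat p|\le\frac12\sum_{i=1}^jZ_{\omega_{i-1}}\big|b_{\omega_{i-1}}(u_i)-\hat b^h_{\omega_{i-1}}(u_i)\big|\,\hat f_{i+1}\cdots\hat f_j .$$
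Square and apply Cauchy–Schwarz. In the $i$th term, average over the later literals and then over $u_i$. This gives
$$\mathbb E[w_\omega Z_\omega^2(p-\hat p)^2]\le k\sum_{i=1}^j4^{i-j}\,\mathbb E\big[w_\omega Z_{\omega_{i-1}}^2\|b_{\omega_{i-1}}-\hat b^h_{\omega_{i-1}}\|^2\big].$$
Let $\nu$ count those of $u_1,\dots,u_{i-1}$ that lie in $S$. By (W1), $w_\omega\le4^{1-i+\nu}w_{\omega_{i-1}}$. Also $\mathbb E4^\nu\le(1+6\delta)^k\le2$. Conditioning on the first $i-1$ literals bounds the $i$th expectation by $2\cdot4^{1-i}\mathcal E_h$. ∎

**Lemma 9.** For $1\le h\le L$, $\ \tilde{\mathcal E}_h\le k^42^{-k}\mathcal E_{h-1}$.

*Proof.* Fix $\omega$ with $|S|\le k(L-h)$, and fix $v\notin S$. For $s=\pm1$, with $\ell$ as in (4), put
$$X_s(\tau)=Z_{\omega[v,s,\tau]}-Z_{\omega[v,s,0]}\prod_{\substack{(t,a)\in\Phi\\ \ell\in a,\ t<\tau}}\big(1-\hat p^{h-1}_{\omega[v,s,t]}(t,a\setminus\ell)\big).$$
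Write $\tilde b=\tilde b^h_\omega(v)$. We always have $\hat W_+(1-\tilde b)=\hat W_-(1+\tilde b)$. Hence
$$Z_\omega(b_\omega(v)-\tilde b)=X_+(1)(1-\tilde b)-X_-(1)(1+\tilde b).$$
The square of this expression is at most $4(X_+(1)^2+X_-(1)^2)$.

Fix $s$, take $w'$ from (W2), and put $g(t)=\mathbb E[w'X_s(t)^2]$, so that $g(0)=0$. First reveal all clauses not containing $\ell$, which determines $w'$. Then reveal the clauses containing $\ell$ in time order. By (I), the process $X_s$ is adapted.

A clause arriving at time $t$ changes $X=X_s(t)$ to $X(1-\hat p)+Y$, where $Y=Z_{\omega[v,s,t]}(\hat p-p)$. So $X^2$ increases by at most
$$X^2(-2\hat p+2\hat p^2)+2XY+2Y^2 .$$
By (I), the estimates in the state $\omega[v,s,t]$ and its extensions do not depend on the presence of this clause, or of later clauses containing $\ell$. Thus Lemma 8 applies with $j=K$. In particular $Y$ has conditional mean zero, so the term $2XY$ disappears. The compensation formula gives
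$$g'(t)\le(-2\lambda+1)g(t)+2De^{2\lambda(1-t)}\cdot8k^24^{-K}\mathcal E_{h-1}.$$
Integrating, $g(1)\le16eDk^24^{-K}\mathcal E_{h-1}$. Now use $w_\omega\le w'$, sum over $s$, and average over $v$. We get $\tilde{\mathcal E}_h\le256e\lambda k^22^{-k}\mathcal E_{h-1}\le k^42^{-k}\mathcal E_{h-1}$. ∎

**Proposition 10.** Let $c$ be an independent uniform $j$-clause, $1\le j\le k$. Let $p$ and $\hat p^h$ be its true and estimated violation probabilities in the empty state. For $0\le h\le\zeta n-1$,
$$\mathbb E\big[\mathbf 1_{\mathcal A}\,|p-\hat p^h|\big]\le2^{k-kh/5}.$$

*Proof.* Take $L=h+1$. If $w_\omega>0$ and $\|b_\omega\|^2>3r$, then Lemma 2 gives $w_\omega Z_\omega^2\le e^{-\eta n}/r$. Lemma 6 and Minkowski's inequality therefore give, for $l\le L$,
$$\sqrt{\mathcal E_l}\le\frac5r\sum_{i=0}^l\chi^{l-i}\sqrt{\tilde{\mathcal E}_i}+2\sqrt{e^{-\eta n}/r}.$$

Put $M=e^{kL/100}$ and $\rho=2^{-k/3}$. We claim that $\sqrt{\mathcal E_l}\le M\rho^l$. Lemma 7 gives $\mathcal E_0=\tilde{\mathcal E}_0\le M^2$. For $l\ge1$, induction and Lemma 9 bound the first term above by
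$$5k^3\big(\chi/\rho+2k^22^{-k/6}\big)M\rho^l\le\tfrac12M\rho^l.$$
The second term is at most $\frac12\rho^L$, because $\zeta$ is small. This proves the claim.

By Lemma 8, $\mathbb E[w_\emptyset Z^2(p-\hat p^h)^2]\le2k^2M^2\rho^{2h}$. On $\mathcal A$ we have $w_\emptyset=N_\emptyset^{-2}$ and $N_\emptyset\le2Z^\theta$. Since $e^{7k}\theta n\le L$, (3) gives $\mathbb E[\mathbf 1_{\mathcal A}N_\emptyset/Z]\le4e^L$. By Hölder's inequality,
$$\mathbb E\big[\mathbf 1_{\mathcal A}|p-\hat p^h|^{2/3}\big]\le(2k^2M^2\rho^{2h})^{1/3}(4e^L)^{2/3}\le2^{k-kh/5}.$$
The result follows because $|p-\hat p^h|\le1$. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Let $\Phi_i$ consist of the first $i$ input clauses, timed in their input order. Let $p_i$ and $\hat p_i^h$ be the true and estimated probabilities that a solution of $\Phi_i$ violates clause $i+1$. Then $Z=2^n\prod_{i<m}(1-p_i)$.

Put $h=\lceil(5/k)\log_2(n^{11}/\varepsilon)\rceil$. If $h>\zeta n-1$, count by enumeration, which takes time $(n/\varepsilon)^{O_k(1)}$. Otherwise output
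$$\hat Z=2^n\prod_{i<m}(1-\hat p^h_i).$$

*Accuracy.* The formula $\Phi_i$ is the Poisson formula of density $i/n$, conditioned on an event of probability $\Omega(n^{-1/2})$. In the Poisson model we have two bounds.

* For each $h$, Lemma 5 and Proposition 10 give $|p-\hat p^h|\le n^42^{-kh/5}$, except with probability $O(n^{-4})$.
* Take $\theta=n^{-2}$ in (3), and note that $Z^\theta\ge\theta Z(\Phi-a)$ for every $a\in\Phi$. Except with probability $O(n^{-3})$, we get $Z(\Phi)\ge n^{-5}Z(\Phi-a)>0$ for all $a\in\Phi$.

Take a union bound over $i$ and $h$. With probability $1-O(1/n)$, all $i$ and $h$ satisfy $1-p_i\ge n^{-5}$ and $|p_i-\hat p_i^h|\le n^42^{-kh/5}$. Each factor of $\hat Z$ then has relative error at most $\varepsilon n^{-2}$, which suffices.

*Running time.* Let $T_h$ be the supremum, over deterministic $\omega$ and $v$, of the expected number of calls needed to evaluate $(\tilde b^h_\omega(v),y^h_\omega(v),\hat b^h_\omega(v))$ in the Poisson model.

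This evaluation involves $2^{O(k)}$ variables, namely $v$ and its neighbours under $A$. For each of them it makes one call at level $h-1$, and at most $k$ further calls for each clause containing that variable. That clause has a true literal in the states of these further calls. By (I) and Mecke's formula, $T_h\le2^{O(k)}(1+2Dk)T_{h-1}$. Hence $T_h\le2^{O(kh)}$.

By Markov's inequality and the same union bound, the number of calls is at most $n^{O(1)}2^{O(kh)}$ for all $i$ and $h$, with probability $1-O(1/n)$. Use exact rational arithmetic. The bit length of the output of a call is at most $2^{O(k)}$ times the total bit length returned by its subcalls. So the total time is $(n2^{kh})^{O(1)}$, which is polynomial in $n/\varepsilon$. ∎

Outside the enumeration case, the exponent of the running time is an absolute constant.

### Proof of Theorem 2

Put $\pi^h=\mathcal R^h_\alpha\delta_{1/2}$. These laws are symmetric about $1/2$. We first check by induction that $\mathbb E_{\pi^h}(2\mu-1)^2\le r$.

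If this holds at one step, then $e^\lambda W_\pm$ has mean one and variance at most $\exp(2D4^{-K})-1=O(k2^{-k})$. Moreover
$$\frac{|W_+-W_-|}{W_++W_-}\le\max_\pm|e^\lambda W_\pm-1|.$$
So it holds at the next step.

*Marginals.* The sparsity of $A$ was used only for the running time. We may therefore apply Proposition 10 with $A=\frac1n\mathbf 1\mathbf 1^{\mathsf T}$, for which $y^h_\omega=\|\tilde b^h_\omega\|^2\mathbf 1$.

Fix $h$, and consider states of bounded size. Without the filter, the recursion at $v$ equals $h$ rounds of Belief Propagation, unless the depth-$h$ neighbourhood of $v$ contains a cycle or meets $S$. With high probability there are only $o(n)$ such $v$, uniformly over these states. By the law of large numbers for local neighbourhoods, the empirical law of the Belief Propagation marginals tends to $\pi^h$. Induction on the level now gives $\|\tilde b^i_\omega\|^2\le r+o(1)$ for $i\le h$, so the filter discards nothing.

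Proposition 10 with $j=1$ gives the stated error bound for Belief Propagation. It also shows that $(\pi^h)$ is Cauchy in Wasserstein distance, since each $\pi^h$ approximates the empirical law of the true marginals within $2^{k-kh/5}+o(1)$. Call the limit $\pi_\alpha$. With $j=k$, it shows that the conditional law of $p$ given $\Phi$ converges in probability to the law of $\mu_1\cdots\mu_k$, with independent $\mu_i\sim\pi_\alpha$.

*Entropy.* Insert the clauses in time order. Then
$$\ln Z=n\ln2+\sum_{(t,a)\in\Phi}\ln(1-p_{t,a}),$$
where $p_{t,a}$ is the violation probability in $\Phi_{<t}$.

For an independent clause $a$, the formula $\Phi_{<t}+a$ has likelihood ratio $N/(\alpha tn)$ with respect to $\Phi_{<t}$, where $N$ is the number of clauses. By Cauchy–Schwarz and Lemma 5, it fails $\mathcal A$ at density $\alpha t$ with probability $O(n^{-5})\sqrt{1+1/(\alpha tn)}$. By Mecke's formula, with high probability no insertion fails in this way.

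On the event that an insertion does not fail, (2) bounds the expectation of $1/(1-p_{t,a})$ by $2e^{6k}$. Truncating the logarithms below at $-B$ therefore changes the sum over these insertions by $O(e^{-B}n)$ in expectation.

The truncated sum differs from its compensator by a martingale of variance at most $\alpha nB^2$. By bounded convergence, the compensator divided by $n$ tends in probability to
$$\int_0^\alpha\mathbb E_{\pi_t}\max\{\ln(1-\mu_1\cdots\mu_k),-B\}\,dt.$$
Let $B\to\infty$. The limit is finite, because Fatou's lemma gives $\mathbb E_{\pi_t}(1-\mu_1\cdots\mu_k)^{-1}\le2e^{6k}$. ∎

## 7. Colourings: proof of Theorem 3

This section has its own notation. Let $p=d/n$, let $A_e$ indicate that the pair $e$ is an edge of $G$, and let $Z$ count the proper colourings. For $e=uv$ and uniform $\sigma\in[q]^n$, put $\phi_e=(1-q\mathbf 1\{\sigma_u=\sigma_v\})/(q-1)$. It suffices to approximate
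$$Q:=\frac Z{q^n(1-1/q)^{|E(G)|}}=\mathbb E_\sigma\prod_e(1+A_e\phi_e).$$

We use two published facts.

* (Ellis and Wang [14].) If $\rho$ is a law on $[q]$ and $\mathsf u$ is the uniform law, then $\mathrm{KL}(\rho\|\mathsf u)\ge\frac{(q-1)\ln(q-1)}{q-2}\,|\rho-\mathsf u|_2^2$.
* (Bapst, Coja-Oghlan and Efthymiou [4].) For fixed $d'<2(q-1)\ln(q-1)$, the variable $\ln Q$ is bounded in probability on $G(n,\lceil d'n/2\rceil)$.

Adding a uniform new edge multiplies $Q$ by at most $n/(n-1)$ in conditional expectation. Extend $G$ to $G(n,\lceil d'n/2\rceil)$, with $d'$ slightly above $d$. The second fact and Markov's inequality then show that $Q(G)\ge1/n$ with high probability.

*Truncation.* Choose a rational $R>1$ with $dR^3<2(q-1)\ln(q-1)$. Let $\mathcal B$ be the set of $\sigma$ whose class sizes $n_i$ are all at most $Rn/q$. Define
$$P(z)=\sum_jP_jz^j=\mathbb E_\sigma\Big[\mathbf 1_{\mathcal B}\prod_e\big(1+p\phi_e+z(A_e-p)\phi_e\big)\Big].$$
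Every $\sigma$ has $\sum_e\phi_e\le n/2$. So the nonnegative variable $Q-P(1)$ has mean at most $e^{d/2}\mathbb P(\sigma\notin\mathcal B)=e^{-\Omega(n)}$.

For $|z|=R$, independence of the edges and the same inequality give
$$\mathbb E|P(z)|^2\le O(1)\,\mathbb E_{\sigma,\tau}\Big[\mathbf 1_{\mathcal B}(\sigma)\exp\Big(\frac{dR^2}{2n}\sum_{u,v}\phi_{uv}(\sigma)\phi_{uv}(\tau)\Big)\Big].$$
Let $N_{ij}$ count the vertices with $(\sigma_v,\tau_v)=(i,j)$. Put $\rho_i=N_{i\cdot}/n_i$, and let $\Pi$ project onto $\mathbf 1^\perp$ in $\mathbb R^q$. Then
$$\sum_{u,v}\phi_{uv}(\sigma)\phi_{uv}(\tau)=\frac{q^2}{(q-1)^2}\|\Pi N\Pi\|_F^2\le\frac{q^2}{(q-1)^2}\sum_in_i^2|\rho_i-\mathsf u|_2^2 .$$
For $\sigma\in\mathcal B$, the exponent is therefore at most
$$\frac{q\ln(q-1)}{q-1}\sum_in_i|\rho_i-\mathsf u|_2^2\le\sum_in_i\mathrm{KL}(\rho_i\|\mathsf u).$$
Given $\sigma$, each matrix $N$ has probability at most $\exp(-\sum_in_i\mathrm{KL}(\rho_i\|\mathsf u))$. Hence $\mathbb E|P(z)|^2=O(n^{q^2})$.

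By Parseval's identity and Markov's inequality, with high probability $|P_j|\le n^{O(1)}R^{-j}$ for all $j$. So for $\varepsilon\ge e^{-cn}$, with $c>0$ small, $\sum_{j\le L}P_j$ approximates $Q$ within a factor $1\pm\varepsilon$ for some $L=O(\ln(n/\varepsilon))$. For smaller $\varepsilon$, enumerate.

*Computing the coefficients.* We use connected subgraphs, as in [23], and work with power series modulo $z^{L+1}$. Put $g_e=1+p(1-z)\phi_e$. The product defining $P$ equals
$$\prod_eg_e\cdot\prod_{e\in E(G)}(1+z\phi_e/g_e).$$
The first factor depends only on the class sizes. So it suffices to sum the second factor over all $\sigma$ with given class sizes.

By polynomial interpolation at the points $x\in\{1,\dots,n+1\}^q$, this reduces to computing $f(E(G))$. Here $f(H)=\mathbb E\prod_{e\in H}(1+z\phi_e/g_e)$, with independent colours whose law is proportional to $x$. Möbius inversion gives
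$$\ln f(E(G))=\sum_{H\subseteq E(G)}c(H),\qquad c(H)=\sum_{H'\subseteq H}(-1)^{|H\setminus H'|}\ln f(H').$$
Since $f$ is multiplicative over components, $c(H)=0$ for disconnected $H$. Giving each term $z\phi_e/g_e$ its own formal multiplier shows that $z^{|H|}$ divides $c(H)$. So only connected $H$ with at most $L$ edges contribute, and each takes time $n^{O(1)}e^{O(L)}$.

The expected number of such subgraphs is at most
$$\sum_{v\le\min(n,L+1)}\binom nvv^{v-2}p^{v-1}(1+p)^{v^2/2}\le ne^{O(L)}.$$
By Markov's inequality, with high probability there are at most $n^2e^{O(L)}$ of them, simultaneously for all $L$. They can be listed by adding one edge at a time. The total time is $(n/\varepsilon)^{O(1)}$. ∎

## References

1. D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
2. D. Achlioptas, A. Naor. The two possible values of the chromatic number of a random graph. *Ann. Math.* 162 (2005).
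3. N. Alon. Explicit expanders of every degree and size. *Combinatorica* 41 (2021).
4. V. Bapst, A. Coja-Oghlan, C. Efthymiou. Planting colourings silently. *Combin. Probab. Comput.* 26 (2017).
5. F. Bencs, B. Huang, D. Lee, K. Liu, G. Regts. On zeros and algorithms for disordered systems: mean-field spin glasses. 2025.
6. A. Chatterjee et al. The random $k$-SAT Gibbs uniqueness threshold revisited. 2025.
7. Zejia Chen, C. Wang, X. Zhang. Zero-freeness for random regular graphs up to the replica symmetry breaking threshold. arXiv:2610.40510.
8. Zongchen Chen, A. Lonkar, C. Wang, K. Yang, Y. Yin. Counting random $k$-SAT near the satisfiability threshold. arXiv:2411.02980.
9. A. Coja-Oghlan. A better algorithm for random $k$-SAT. *SIAM J. Comput.* 39 (2010).
10. A. Coja-Oghlan, N. Müller, J. Ravelomanana. Belief Propagation on the random $k$-SAT model. *Ann. Appl. Probab.* 32 (2022).
11. A. Coja-Oghlan, K. Panagiotou. The asymptotic $k$-SAT threshold. *Adv. Math.* 288 (2016).
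12. J. Ding, A. Sly, N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. Math.* 196 (2022).
13. C. Efthymiou. Deterministic counting of graph colourings using sequences of subgraphs. arXiv:0909.5224.
14. R. Ellis, K. Wang. Limit theorems for the empirical vector of the Curie–Weiss–Potts model. *Stochastic Process. Appl.* 35 (1990).
15. A. Galanis, L. Goldberg, H. Guo, K. Yang. Counting solutions to random CNF formulas. *SIAM J. Comput.* 50 (2021).
16. A. Galanis, X. Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185.
17. A. Harbuzova, S. Lepsveridze, M. Majid, A. Moitra. Color coding for the Sherrington–Kirkpatrick model. arXiv:2610.10443.
18. K. He, K. Wu, K. Yang. Improved bounds for sampling solutions of random CNF formulas. SODA 2023.
19. F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian, L. Zdeborová. Gibbs states and the set of solutions of random constraint satisfaction problems. *PNAS* 104 (2007).
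20. J. Liu, P. Lu. FPTAS for counting monotone CNF. SODA 2015.
21. R. Monasson, R. Zecchina. Entropy of the $K$-satisfiability problem. *Phys. Rev. Lett.* 76 (1996).
22. A. Montanari, D. Shah. Counting good truth assignments of random $k$-SAT formulae. SODA 2007.
23. V. Patel, G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. *SIAM J. Comput.* 46 (2017).
24. M. Talagrand. *Spin Glasses: A Challenge for Mathematicians.* Springer, 2003.
25. D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.
26. M. Zhu, S. Martínez. Discrete-time dynamic average consensus. *Automatica* 46 (2010).
27. Fast almost-uniform sampling of random $k$-SAT solutions. arXiv:2610.10474.
28. Spatial mixing and deterministic approximate counting of multi-spin systems beyond bounded degree graphs. arXiv:2609.12352.
29. The satisfiability threshold for random $K$-SAT and the zero-temperature Mézard–Parisi formula. arXiv:2611.35973.
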